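\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\rs}{\operatorname{rs}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Hilbert transforms and rigidity of Fourier multipliers on higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

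\keywords{Hilbert transforms, Fourier multipliers, noncommutative $L_p$-spaces, higher rank lattices, buildings}
\subjclass[2020]{Primary: 46L52, 43A22, 22E40}

\begin{abstract}
We study Fourier multipliers on the noncommutative $L_p$-spaces of a lattice in a simple algebraic group of rank at least two, for every $1<p<\infty$ with $p\neq2$. We prove that such a lattice carries no Hilbert transform: if a bounded multiplier has boundary values on the Furstenberg boundary, then they are constant. We further prove that every bounded multiplier, with no regularity assumption, is almost periodic near a typical distant point of the lattice. For $\SL_r(\Z)$, $r\ge3$, this means asymptotic invariance under congruence subgroups, with an explicit rate. Complete boundedness is never assumed. The main tool is an inequality showing that $L_p$-multipliers do not correlate with Rudin--Shapiro signs along free cubes. As an application, the projections onto words with a given initial letter, which are bounded for graph products, are shown to be unbounded for all $p\ne2$ for lattices acting on higher rank Bruhat--Tits buildings.
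\end{abstract}

\maketitle

\section{Introduction}

The Hilbert transform on the circle is the Fourier multiplier with symbol $-i\sgn(n)$. This symbol records the end of $\Z$ towards which a frequency points. M.~Riesz \cite{Riesz} proved that it is bounded on $L_p$ for $1<p<\infty$, and Cotlar \cite{Cotlar} later derived this from a quadratic identity. Thus, away from the endpoints, a Fourier multiplier can distinguish directions at infinity.

Mei and Ricard \cite{MR} found the same phenomenon in free groups and free products, where every bounded symbol depending on the first letter is an $L_p$-multiplier. Gonz\'alez-P\'erez, Parcet and Xia \cite{GPX} extended it to groups acting on trees. For example, the sign of the inner product of the two rows is an $L_p$-multiplier on $\mathrm{PSL}_2(\Z)$. Lu and Xia treated certain Coxeter groups and buildings in \cite{LX1}, and graph products in \cite{LX2}. All these results rest on a Cotlar identity coming from a tree-like structure, and they leave open how far the phenomenon extends. The natural test case is a lattice in a simple group of higher rank. It has a rich boundary, and in the nonarchimedean case it acts on a building, but it fixes a point in every tree.

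In this paper we show that these lattices have no Hilbert transforms, for any $p\ne2$. In fact we describe the typical behaviour at infinity of all their bounded $L_p$-multipliers.

The closest earlier results concern completely bounded multipliers, which can be studied through Schur multipliers on the ambient group. Lafforgue and de la Salle \cite{LdlS} showed that spherical Schur multipliers on $\SL_3$ converge at infinity when $p>4$; see also \cite{PRS}. Lai and Liu \cite{LL} recently proved that the resulting obstruction to approximation disappears for $4/3\le p\le4$. Parcet, de la Salle and Tablate \cite{PST} ruled out completely bounded Hilbert transforms with smooth boundary on higher rank simple Lie groups. Their argument is local, so it does not apply to a lattice. Kakeya sets give further obstructions, for semidirect products in \cite{PR} and for Schur multipliers in \cite{dlS}. For multipliers that are only bounded, the passage to Schur multipliers is not available. Even with complete bounds it loses information on free groups \cite{GPPW}. We therefore work inside the lattice throughout.

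\subsection*{Fourier multipliers on higher rank lattices}
Let $\Gamma$ be a countable group, $\mathcal{L}\Gamma$ its von Neumann algebra, and $1<p<\infty$. We write $M_p(\Gamma)$ for the space of functions $m:\Gamma\to\C$ such that $T_m:\lambda_g\mapsto m(g)\lambda_g$ is bounded on $L_p(\mathcal{L}\Gamma)$, with $\|m\|_{M_p}=\|T_m\|$. We always assume $p\neq2$ and put
\[
\sigma=\min\Big\{\Big|\frac12-\frac1p\Big|,\frac14\Big\}>0 .
\]

Let $k$ be a local field of characteristic different from $2$. Let $\mathbf G$ be a connected, simply connected, absolutely almost simple $k$-group of $k$-rank at least $2$, and put $G=\mathbf G(k)$. By a \emph{higher rank lattice} we mean a lattice $\Gamma$ in such a group, cocompact or not. Examples are $\SL_r(\Z)$ for $r\ge3$, $\Sp_4(\Z)$, and the lattices in $\SL_3(\mathbb Q_\ell)$. The \emph{Furstenberg boundary} is $B=G/P$, where $P$ is a minimal parabolic subgroup, with its $G$-invariant measure class.

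\subsection*{Hilbert transforms and boundary values}
We say that $m:\Gamma\to\C$ has \emph{boundary values} $f\in L_\infty(B)$ if for almost every $\xi\in B$ there is a sequence $(\omega_j)$ in $\Gamma$ such that
\[
\lim_j m(\gamma\omega_j)=f(\gamma\xi)\qquad\text{for all }\gamma\in\Gamma .
\]
The same definition makes sense for a free group and the space of its ends. The symbols of Mei and Ricard have nonconstant boundary values, and we take this as the defining feature of a Hilbert transform.

To treat symbols with no boundary values, we observe them along a random walk. A \emph{Furstenberg measure} is a fully supported probability measure $\mu$ on $\Gamma$ whose Poisson boundary is $B$, with a measure in the above class. Furstenberg \cite{Fur} constructed one on every lattice when $k=\R$. We let $\Gamma$ act on functions by
\[
(\gamma m)(g)=m(g\gamma),
\]
so that $\gamma m$ is the symbol $m$ as seen from the point $\gamma$.

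\subsection*{Our main results}
Our main tool holds in every group. A \emph{frame} of length $n$ is a family of $2n$ elements $g_{i,a}\in\Gamma$, with $1\le i\le n$ and $a\in\{0,1\}$. It is \emph{free} if no nontrivial reduced word of length at most $6n$ in these $2n$ letters is equal to $e$ in $\Gamma$. For $\eps\in\{0,1\}^n$ put
\[
g(\eps)=g_{1,\eps_1}\cdots g_{n,\eps_n},\qquad
Q(\eps)=\sum_{i=1}^{n-1}\eps_i\eps_{i+1},\qquad \rs(\eps)=(-1)^{Q(\eps)} .
\]
We call $\{g(\eps)\}$ the \emph{cube} of the frame. The numbers $\rs(\eps)$ are the Rudin--Shapiro signs \cite{Rudin}. We write $\E_\eps$ for the uniform average.

\begin{mainthm}\label{thmA}
Let $\Gamma$ be a countable group and $m\in M_p(\Gamma)$. For every free frame of length $n$,
\[
\big|\E_\eps\,\rs(\eps)\,m(g(\eps))\big|\le5\,n^{-\sigma}\|m\|_{M_p}.
\]
\end{mainthm}

In higher rank, nonconstant boundary values force these signs to appear. A long element of $\Gamma$ that follows a wall of the Weyl chamber contracts $B$ onto a panel. In a product of such elements, each junction acts on the panel by a perspectivity. When two simple roots are not orthogonal, four perspectivities can compose to a nontrivial involution $\pi$, and the cube then acts on the panel by $\pi^{Q(\eps)}$. This leads to our second result.

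\begin{mainthm}\label{thmB}
Let $\Gamma$ be a higher rank lattice and $p\neq2$. If $m\in M_p(\Gamma)$ has boundary values $f$, then $f$ is constant almost everywhere.
\end{mainthm}

The third result makes no assumption on the symbol. Recall that a measure preserving action has \emph{discrete spectrum} if its $L_2$-space is spanned by finite-dimensional subrepresentations.

\begin{mainthm}\label{thmC}
Let $\Gamma$ be a higher rank lattice, $p\ne2$ and $m\in M_p(\Gamma)$. Let $\omega_N$ have law $\mu^{*N}$, where $\mu$ is a Furstenberg measure.
\begin{enumerate}
\item[(i)] Every limit point of the laws of the random functions $\omega_Nm$ is $\Gamma$-invariant, and its ergodic components have discrete spectrum.
\item[(ii)] Let $\Gamma=\SL_r(\Z)$ with $r\ge3$. For every $d\geq2$ and every $\gamma\equiv1\pmod{d!}$,
\[
\limsup_{N\to\infty}\ \E\,\big|m(\gamma\omega_N)-m(\omega_N)\big|^2\le40\,d^{-\sigma}\|m\|_{M_p}^2 .
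\]
\end{enumerate}
\end{mainthm}

In particular, if the Fourier projection onto a set $A\subseteq\SL_r(\Z)$ is bounded on $L_p$ for one $p\neq2$, then near a typical distant point $A$ is almost a union of cosets of a congruence subgroup. This periodic part cannot be removed, because every function on a finite quotient of $\Gamma$ is a multiplier. The restriction to typical points is also necessary, because a Hilbert transform on a free subgroup extends by zero to a multiplier on $\Gamma$. Theorem \ref{thmB} fails in rank one, by \cite{MR,GPX}.

As an application, we settle the boundedness problem for the natural higher rank analogues of the transforms in \cite{GPX,LX2}. These are the sign of the inner product of two rows on lattices in $\SL_r(\R)$, and the initial letter projections for lattices acting on Bruhat--Tits buildings. Both are unbounded for all $p\ne2$; see Theorem \ref{thm:app}.

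\section{Preliminaries}

We refer to \cite{PX} for noncommutative $L_p$-spaces, and to \cite{BT,Mar} for algebraic groups and their lattices.

\subsection*{Fourier multipliers}
Let $\tau$ be the trace on $\mathcal L\Gamma$, and write $x=\sum_g\widehat x(g)\lambda_g$ for $x\in\C\Gamma$. If $p'$ is the conjugate exponent, then
\begin{equation}\label{eq:norm}
\|m\|_{M_p}=\sup\Big\{\Big|\sum_gm(g)\widehat x(g)\overline{\widehat y(g)}\Big|:\ x,y\in\C\Gamma,\ \|x\|_p\le1,\ \|y\|_{p'}\le1\Big\}.
\end{equation}
Conjugating all Fourier coefficients preserves every $L_p$-norm. Hence $m$ and $\overline m$ have the same norm, and $M_p=M_{p'}$ isometrically. By interpolation, $\|m\|_\infty\le\|m\|_{M_q}\le\|m\|_{M_p}$ for $q$ between $p$ and $p'$.

Let $\K$ denote the unit ball of $M_p(\Gamma)$. It is stable under pointwise products, complex conjugation, and left and right translations. By \eqref{eq:norm}, it is convex, and it is compact and metrizable for pointwise convergence.

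\subsection*{Parabolic subgroups and panels}
Let $S\subseteq P$ be the group of $k$-points of a maximal $k$-split torus. The relative root system is irreducible of rank at least $2$, and possibly not reduced. For a simple root $\alpha$, let $P_\alpha=L\ltimes V$ be the parabolic subgroup containing $P$ whose Levi factor $L\supseteq S$ has as roots those proportional to $\alpha$. Let $V^-$ be the unipotent radical of the opposite parabolic subgroup. The \emph{panel} of type $\alpha$ is
\[
Y=P_\alpha/P\subseteq B .
\]
We use the following standard facts.
\begin{enumerate}
\item[(P1)] The groups $V$ and $S\cap\ker\alpha$ fix $Y$ pointwise, and $L$ is $2$-transitive on $Y$.
\item[(P2)] The map $(v,y)\mapsto vy$ is a homeomorphism from $V^-\times Y$ onto an open conull set $\Omega\subseteq B$, and it preserves measure classes. We define $\pr:\Omega\to Y$ by $\pr(vy)=y$. This map is $L$-equivariant.
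\item[(P3)] The subgroups $P_\alpha$ generate $G$.
\end{enumerate}
Since the rank is at least $2$, we can fix $t\in S\cap\ker\alpha$ with $|\beta(t)|>1$ for all simple roots $\beta\ne\alpha$. Then $t^Nvt^{-N}\to e$ uniformly on compact subsets of $V^-$, and $t^Nvy=(t^Nvt^{-N})y$ for $y\in Y$. Therefore
\begin{equation}\label{eq:contract}
t^N\xi\longrightarrow\pr(\xi)\qquad\text{uniformly on compact subsets of }\Omega .
\end{equation}

\subsection*{Lattices}
A higher rank lattice $\Gamma$ has property (T), so it is finitely generated and not virtually solvable. By the Howe--Moore theorem \cite{HM}, the action of $G$ on $G/\Gamma'$ is mixing for every lattice $\Gamma'$.

\begin{lem}\label{lem:mix}
Let $\Gamma'\le\Gamma$ have finite index, let $x\in\Gamma$ and $h,h'\in G$, and let $b\in G$ satisfy $b^N\to\infty$. There are $u_N,u_N'\to e$ in $G$ such that $hu_Nb^Nu_N'h'\in x\Gamma'$ for all large $N$.
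\end{lem}

\begin{proof}
Let $U$ be an open neighbourhood of $e$. By mixing, $b^NUh'\Gamma'$ meets $U^{-1}h^{-1}x\Gamma'$ for all large $N$. Hence $hUb^NUh'$ meets $x\Gamma'$. Now let $U$ shrink slowly with $N$.
\end{proof}

Larsen and Shalev \cite{LS} proved that if a finitely generated linear group is not virtually solvable, then independent Haar random elements of its profinite completion are almost surely free. The Haar measure of the set of solutions of a relation is the limit of the proportions of solutions in the finite quotients. Applying this to the finitely many relations of length at most $6n$ gives the following.

\begin{lem}\label{lem:free}
For every $n\geq1$ and $\delta>0$ there is a finite quotient $\Gamma/\Gamma'$ in which a proportion at least $1-\delta$ of the frames of length $n$ are free.
\end{lem}

Note that every lift to $\Gamma$ of a free frame in $\Gamma/\Gamma'$ is free.

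\section{A Rudin--Shapiro inequality on free cubes}

In this section $\Gamma$ is any countable group, and we fix a free frame of length $n$. For a word $\zeta\in\{0,1\}^j$ with $j\le n$ we write $g(\zeta)=g_{1,\zeta_1}\cdots g_{j,\zeta_j}$. Given $u:\{0,1\}^n\to\C$, put
\[
D_j(u)=\E_{\zeta,\eta}\Big|\E_\rho\,u(\zeta\rho)\overline{u(\eta\rho)}\Big|^2,\qquad
D(u)=\big(\E_\eps|u(\eps)|^2\big)^2+\frac12\sum_{j=1}^nD_j(u).
\]
Here $(\zeta,\eta)$ is uniform among the pairs in $\{0,1\}^j$ with $\zeta_j\ne\eta_j$, and $\rho$ is uniform in $\{0,1\}^{n-j}$. Define
\[
x_u=2^{-n/2}\sum_\eps u(\eps)\lambda_{g(\eps)} .
\]

\begin{lem}\label{lem:four}
We have $\|x_u\|_4^4=D(u)$.
\end{lem}

\begin{proof}
Let $\eps\ne\eps'$, and let $j$ be the last position where they differ. Write $\eps=\zeta\rho$ and $\eps'=\eta\rho$ with $\zeta,\eta\in\{0,1\}^j$. Then $g(\eps)g(\eps')^{-1}=g(\zeta)g(\eta)^{-1}$, and this reduced word determines $(\zeta,\eta)$. Hence
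\[
x_ux_u^*=\E_\eps|u(\eps)|^2\,\mathbf 1+\sum_{j=1}^n\sum_{\zeta_j\ne\eta_j}2^{-j}\Big(\E_\rho\,u(\zeta\rho)\overline{u(\eta\rho)}\Big)\lambda_{g(\zeta)g(\eta)^{-1}} .
\]
The group elements on the right are distinct because the frame is free. There are $4^j/2$ pairs $(\zeta,\eta)$ for each $j$, so the square of the $L_2$-norm is $D(u)$.
\end{proof}

We also need the strong Haagerup inequality of Kemp and Speicher \cite{KS}. It states that in a free group,
\begin{equation}\label{eq:KS}
\|x\|\le\sqrt{\mathrm e(n+1)}\,\|x\|_2
\end{equation}
whenever $x$ is supported on words of length $n$ in the generators that involve no inverses.

\begin{prop}\label{prop:cube}
For every $m\in M_p(\Gamma)$ and every $u:\{0,1\}^n\to\C$,
\[
\big|\E_\eps\,u(\eps)\,m(g(\eps))\big|\le4\,n^{-\sigma}D(u)^{1/4}\|m\|_{M_p}.
\]
\end{prop}

\begin{proof}
By duality and interpolation we may assume $2<p\le4$, so that $\sigma=1/2-1/p$. Let $c=x_u$ for the constant function $u=1$. Lemma \ref{lem:four} gives $\|c\|_4^4=1+n/2$.

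The number $\|c\|_6^6$ counts trivial words of length $6n$. It therefore has the same value as in the free group on the $2n$ letters of the frame. In that group \eqref{eq:KS} applies, and we get $\|c\|_6^6\le\mathrm e(n+1)\|c\|_4^4\le\mathrm e(n+1)^2$. By H\"older's inequality,
\[
\|c\|_q\le\mathrm e^{1/6}(n+1)^{1/2-1/q}\qquad(4\le q\le6).
\]
Put $y=cc^*c$. Since $|y|=|c|^3$ and $4\le3p'\le6$, we obtain
\[
\|y\|_{p'}=\|c\|_{3p'}^3\le\sqrt{\mathrm e}\,(n+1)^{1/2+1/p}.
\]

The coefficient $\widehat y(g(\eps))$ can also be computed in the free group. There $c$ is invariant under the automorphisms exchanging $g_{i,0}$ and $g_{i,1}$, so this coefficient does not depend on $\eps$. From $\tau(yc^*)=1+n/2$ we find $\widehat y(g(\eps))=2^{-n/2}(1+n/2)$. Consequently
\[
\Big(1+\frac n2\Big)\big|\E_\eps\,u(\eps)m(g(\eps))\big|=|\tau(T_m(x_u)y^*)|\le\|m\|_{M_p}\|x_u\|_4\|y\|_{p'} .
\]
The result follows from Lemma \ref{lem:four} and $2\sqrt{\mathrm e}\le4$.
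\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $j<n$ and $\zeta_j\ne\eta_j$. Then $\rs(\zeta\rho)\rs(\eta\rho)$ equals $(-1)^{\rho_1}$ times a sign that does not depend on $\rho$. Hence $D_j(\rs)=0$. As $D_n(\rs)=1$, we have $D(\rs)=3/2$. Apply Proposition \ref{prop:cube} and note that $4(3/2)^{1/4}\le5$.
\end{proof}

\section{Boundary values of Fourier multipliers}

From now on $\Gamma$ is a higher rank lattice. Define
\[
\F=\big\{f\in L_\infty(B):\ \text{for almost every $\xi$, the function $\gamma\mapsto f(\gamma\xi)$ lies in }\K\big\}.
\]
This set is convex and is invariant under $f\mapsto f(\gamma\,\cdot)$ for $\gamma\in\Gamma$. By \eqref{eq:norm}, a function $f$ belongs to $\F$ if and only if
\[
\Big\|\sum_\gamma\widehat x(\gamma)\overline{\widehat y(\gamma)}f(\gamma\,\cdot)\Big\|_{L_\infty(B)}\le\|x\|_p\|y\|_{p'}\qquad(x,y\in\C\Gamma),
\]
since countably many pairs $(x,y)$ suffice. Hence $\F$ is weak* closed. We shall prove that it contains only constants.

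\subsection{Reduction to a panel}
The first step adapts the contraction argument from Margulis' factor theorem \cite[Chapter IV]{Mar}.

\begin{lem}\label{lem:panel}
Suppose that $\F$ contains a nonconstant function. Then there are a simple root $\alpha$ and a nonconstant continuous function $\psi$ on the panel $Y$ of type $\alpha$ such that $\psi\circ\pr\in\F$.
\end{lem}

\begin{proof}
Let $f\in\F$ be nonconstant, and fix a bounded Borel representative. Given $\alpha$ and $h\in G$, define $\phi_h\in L_1(Y)$ by $\phi_h(y)=f(hy)$. If $\phi_h$ is essentially constant for almost every $h$, then $f$, viewed in $L_\infty(G)$, is right $P_\alpha$-invariant. By (P3), this fails for some $\alpha$. We fix such an $\alpha$, and a nonconstant $\phi$ in the essential range of the map $h\mapsto\phi_h$ from $G$ to $L_1(Y)$.

We claim that
\begin{equation}\label{eq:claim}
(\phi\circ\pr)(g\,\cdot)\in\F\qquad\text{for every }g\in G .
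\end{equation}
Let $\delta>0$, let $C\subseteq V^-$ be compact, and let $U$ be a neighbourhood of $g^{-1}$. Choose a relatively compact set $E\subseteq G$ of positive measure on which $\|\phi_h-\phi\|_1<\delta$. Since $t^Nvt^{-N}\to e$ uniformly on $C$, continuity of translations in $L_1$ gives
\[
\int_E\int_C\|\phi_{ht^Nvt^{-N}}-\phi_h\|_1\,dv\,dh\longrightarrow0 .
\]
On the other hand, by mixing, the measure of $\{h\in E:ht^N\in\Gamma U\}$ has a positive limit. So we can find $N$ and $h\in E$ such that $b=ht^N$ lies in $\Gamma U$ and the inner integral above is less than $\delta$. As $f(bvy)=\phi_{ht^Nvt^{-N}}(y)$, this yields
\[
\int_C\int_Y|f(bvy)-\phi(y)|\,dy\,dv\le\delta(1+|C|).
\]
Let $C$ exhaust $V^-$, let $\delta(1+|C|)\to0$, and let $U$ shrink. We obtain elements $b_j=\gamma_ju_j$, with $\gamma_j\in\Gamma$ and $u_j\to g^{-1}$, such that $f(b_j\,\cdot)\to\phi\circ\pr$ in measure. The action of $G$ on $L_1(B)$ is norm continuous, so
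\[
f(\gamma_j\,\cdot)=f(b_ju_j^{-1}\,\cdot)\longrightarrow(\phi\circ\pr)(g\,\cdot)
\]
in the weak* topology. This proves \eqref{eq:claim}.

For $l\in L$ we have $(\phi\circ\pr)(l\,\cdot)=\phi(l\,\cdot)\circ\pr$. Let $\psi$ be the average of the functions $\phi(l\,\cdot)$ against a continuous, compactly supported probability density on $L$. Then $\psi$ is continuous because $L$ is transitive on $Y$, and $\psi\circ\pr\in\F$ by convexity. If the density is concentrated close enough to $e$, then $\psi$ is not constant.
\end{proof}

\subsection{An involutive projectivity}
If $w\in V$ and $v\in V^-$ satisfy $wv\in V^-\pi V$ with $\pi\in L$, then (P1) and (P2) give
\[
wvz\in\Omega\quad\text{and}\quad\pr(wvz)=\pi z\qquad(z\in Y).
\]
In the language of buildings, this map is a projectivity of $Y$, composed of four perspectivities. Projectivities are a classical tool in incidence geometry, and were used to study lattices in \cite{BCL}.

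\begin{lem}\label{lem:inv}
Let $y,y'\in Y$ be distinct. There are $w\in V$, $v\in V^-$ and $\pi\in L$ such that $wv\in V^-\pi V$ and $\pi$ exchanges $y$ and $y'$.
\end{lem}

\begin{proof}
The group $L$ normalizes $V$ and $V^-$ and is $2$-transitive on $Y$. So it suffices to find one triple $(w,v,\pi)$ for which $\pi$ acts on $Y$ as a nontrivial involution.

Call a root \emph{non-multipliable} if its double is not a root. By \cite[Th\'eor\`eme 7.2]{BT}, the group $\mathbf G$ has a connected reductive $k$-split subgroup that contains the chosen split torus as a maximal torus, and whose roots are the non-multipliable ones. We work in this subgroup. Choose a simple root $\beta_0\ne\alpha$ that is not orthogonal to $\alpha$. Let $\beta$ be the non-multipliable root in $\{\beta_0,2\beta_0\}$. Then $\langle\alpha,\beta^\vee\rangle\in\{-1,-2,-3\}$.

Suppose first that $\langle\alpha,\beta^\vee\rangle$ is odd. The homomorphism $\SL_2(k)\to G$ attached to $\beta$ sends the upper and lower unipotent subgroups into $V$ and $V^-$. We take for $w$ and $v$ the images of the two matrices on the left of the identity
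\[
\begin{pmatrix}1&-2\\0&1\end{pmatrix}\begin{pmatrix}1&0\\1&1\end{pmatrix}
=\begin{pmatrix}1&0\\-1&1\end{pmatrix}\begin{pmatrix}-1&0\\0&-1\end{pmatrix}\begin{pmatrix}1&2\\0&1\end{pmatrix}.
\]
Then $\pi=\beta^\vee(-1)\in S$ satisfies $\pi^2=e$ and $\alpha(\pi)=-1$. In particular $\pi$ does not centralize the root group of $-\alpha$. That group embeds in $Y$ by $u\mapsto uP$, and $\pi uP=\pi u\pi^{-1}P$. So $\pi$ acts nontrivially on $Y$.

Suppose now that $\langle\alpha,\beta^\vee\rangle=-2$. Then $2\alpha$ is not a root, since it would pair to $-4$ with $\beta^\vee$. Thus $\alpha$ and $\beta$ are the long and the short simple root of a subsystem of type $C_2$. They give a homomorphism $\Sp_4(k)\to G$. Use the symplectic form $x_1y_4-x_4y_1+x_2y_3-x_3y_2$ and blocks of sizes $(1,2,1)$. The block upper unipotent, block diagonal and block lower unipotent subgroups map into $V$, $L$ and $V^-$, respectively. Take
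\[
w=\begin{pmatrix}1&0&1&1\\0&1&0&1\\0&0&1&0\\0&0&0&1\end{pmatrix},\quad
v=\begin{pmatrix}1&0&0&0\\0&1&0&0\\-2&0&1&0\\-1&-2&0&1\end{pmatrix},\quad\text{so that}\quad
wv=\begin{pmatrix}-2&-2&1&1\\-1&-1&0&1\\-2&0&1&0\\-1&-2&0&1\end{pmatrix}.
\]
Gaussian elimination with the pivot $-2$ shows that $wv\in V^-\pi V$, where
\[
\pi=\operatorname{diag}\Big(-2,\ \begin{pmatrix}0&-1/2\\2&0\end{pmatrix},\ -\frac12\Big).
\]
This element represents the reflection in $\alpha$, so it moves the base point of $Y$. Its square $\operatorname{diag}(4,-1,-1,1/4)$ lies in $S\cap\ker\alpha$, and fixes $Y$ pointwise by (P1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
We may assume $m\in\K$. Since $\K$ is invariant under right translations and closed under pointwise limits, we have $f\in\F$. Suppose that $f$ is not constant. Take $\alpha$ and $\psi$ from Lemma \ref{lem:panel}, and points $y,y'\in Y$ with $\psi(y)\neq\psi(y')$. Take $w,v,\pi$ from Lemma \ref{lem:inv}, and put $w_0=v_0=e$, $w_1=w$ and $v_1=v$. For $a,b\in\{0,1\}$ and $z\in Y$ we then have
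\begin{equation}\label{eq:junction}
w_av_bz\in\Omega\qquad\text{and}\qquad\pr(w_av_bz)=\pi^{ab}z .
\end{equation}

Fix $n$. By Lemma \ref{lem:free}, some finite quotient $\Gamma/\Gamma'$ contains a free frame of length $n$. By Lemma \ref{lem:mix}, for all large $N$ this frame has a lift to $\Gamma$ of the form
\[
g^{(N)}_{i,a}=v_a\,u_{N,i,a}\,t^N\,u'_{N,i,a}\,w_a ,\qquad\text{where } u_{N,i,a},\,u'_{N,i,a}\to e\text{ as }N\to\infty .
\]
These lifts are free frames. By \eqref{eq:contract} and \eqref{eq:junction}, if $z\in Y$ and $\xi_N\to v_bz$ in $B$, then $g^{(N)}_{i,a}\xi_N\to v_a\pi^{ab}z$. Start from the point $y=v_0y$ and apply this for $i=n,n-1,\dots,1$. We find
\[
g^{(N)}(\eps)\,y\longrightarrow v_{\eps_1}\pi^{Q(\eps)}y\qquad(\eps\in\{0,1\}^n).
\]
Hence for large $N$ all the points $g^{(N)}(\eps)y$ lie in $\Omega$, and
\begin{equation}\label{eq:pattern}
\psi\big(\pr(g^{(N)}(\eps)y)\big)\longrightarrow\frac{\psi(y)+\psi(y')}2+\frac{\psi(y)-\psi(y')}2\,\rs(\eps).
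\end{equation}

Since $\psi\circ\pr\in\F$, Theorem \ref{thmA} gives
\[
\big|\E_\eps\,\rs(\eps)\,\psi\big(\pr(g^{(N)}(\eps)\xi)\big)\big|\le5n^{-\sigma}
\]
for almost every $\xi\in B$. For fixed large $N$, the left side is continuous near $\xi=y$. Conull sets are dense, so the inequality holds at $y$. Theorem \ref{thmA} for the constant symbol $1$ gives $|\E_\eps\rs(\eps)|\le5n^{-\sigma}$, and we have $|\psi|\le1$. Letting $N\to\infty$ and using \eqref{eq:pattern}, we conclude that
\[
|\psi(y)-\psi(y')|\le20\,n^{-\sigma}.
\]
As $n$ is arbitrary, this is a contradiction.
\end{proof}

\begin{rem}
Lemma \ref{lem:inv} needs a simple root that is not orthogonal to $\alpha$. In a right-angled building, every projectivity from a panel to itself is trivial. This is why the argument does not apply to graph products.
\end{rem}

\section{Almost periodicity at infinity}

The group $\Gamma$ acts continuously on the compact space $\K$. Let $F\in C(\K)$ be given by $F(m)=m(e)$, so that $F(\gamma m)=m(\gamma)$. We first show that stationary measures on $\K$ are invariant, and then we study the invariant ones.

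\subsection{Stationary measures}

\begin{prop}\label{prop:stiff}
Let $\mu$ be a Furstenberg measure. Every $\mu$-harmonic function in $M_p(\Gamma)$ is constant, and every $\mu$-stationary probability measure on $\K$ is $\Gamma$-invariant.
\end{prop}

\begin{proof}
Let $h\in M_p(\Gamma)$ satisfy $h(\gamma)=\sum_gh(\gamma g)\mu(g)$. As $h$ is bounded, it is the Poisson integral of some $f\in L_\infty(B)$. For almost every path $(\omega_N)$ of the random walk, with boundary point $\xi$, martingale convergence gives $h(\gamma\omega_N)\to f(\gamma\xi)$ for all $\gamma$. Thus $h$ has boundary values $f$. By Theorem \ref{thmB}, $f$ is constant, and so is $h$.

Let $\nu$ be stationary, and consider a monomial $\Psi(m)=\prod_im(a_i)\prod_j\overline{m(b_j)}$ with $a_i,b_j\in\Gamma$. For each $m\in\K$, the function $\gamma\mapsto\Psi(\gamma m)$ is a product of left translates of $m$ and $\overline m$, so it lies in $\K$. Hence
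\[
h(\gamma)=\int\Psi(\gamma m)\,d\nu(m)
\]
lies in $\K$. It is harmonic by stationarity, and therefore constant. The monomials span a dense subspace of $C(\K)$, so $\nu$ is invariant.
\end{proof}

\subsection{Invariant measures}
The next result is in the spirit of the theorem that ergodic measures on tame dynamical systems have discrete spectrum; see \cite{KL}. Here Proposition \ref{prop:cube} takes the place of tameness.

Given an invariant probability measure $\nu$ on $\K$ and $d\ge2$, consider the $\sigma$-algebra generated by all subrepresentations of $L_2(\nu)$ of dimension less than $d$. It is $\Gamma$-invariant. Let $E_d$ be the conditional expectation onto it.

\begin{prop}\label{prop:ap}
If $\nu$ is an ergodic invariant probability measure on $\K$, then
\[
\|F-E_dF\|_{L_2(\nu)}^2\le10\,d^{-\sigma}\qquad(d\ge2).
\]
In particular, $(\K,\nu)$ has discrete spectrum.
\end{prop}

\begin{proof}
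Put $F'=F-E_dF$, so that $|F'|\le2$ and $\|F'\|_2\le1$. Given a frame of length $n=d$ and $m\in\K$, define $u_m(\eps)=\overline{F'(g(\eps)m)}$. By invariance of $\nu$,
\[
\int\E_\eps\,u_m(\eps)m(g(\eps))\,d\nu(m)=\int F\,\overline{F'}\,d\nu=\|F'\|_2^2 .
\]
If the frame is free, Proposition \ref{prop:cube} and Jensen's inequality give
\[
\|F'\|_2^2\le4d^{-\sigma}\Big(\int D(u_m)\,d\nu(m)\Big)^{1/4}.
\]
Since $4\cdot34^{1/4}\le10$, it suffices to find a free frame for which the last integral is at most $34$.

Let $\theta$ be a symmetric probability measure on $\Gamma$ with finite generating support and $\theta(e)>0$. By property (T), there is $\kappa<1$ such that, in every unitary representation, the average with respect to $\theta^{*N}$ is within $\kappa^N$ in norm of the projection onto the invariant vectors. Choose the elements $g_{i,a}$ independently with law $\theta^{*N}$, and write $\mathbf E$ for the expectation over this choice. These elements equidistribute in every finite quotient. By Lemma \ref{lem:free}, the frame is free with probability tending to $1$. So it is enough to show that
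\begin{equation}\label{eq:33}
\limsup_{N\to\infty}\mathbf E\int D(u_m)\,d\nu(m)\le33 .
\end{equation}

Fix $j$, and fix $\zeta,\eta\in\{0,1\}^j$ with $\zeta_j\ne\eta_j$. Put
\[
\Phi=\overline{F'\circ g(\zeta)}\cdot F'\circ g(\eta),\qquad g'(\rho)=g_{j+1,\rho_1}\cdots g_{n,\rho_{n-j}},
\]
so that $|\Phi|\le4$. Then
\begin{equation}\label{eq:term}
\int\Big|\E_\rho\,u_m(\zeta\rho)\overline{u_m(\eta\rho)}\Big|^2d\nu(m)=\E_{\rho,\rho'}\big\langle\Phi\circ g'(\rho),\Phi\circ g'(\rho')\big\rangle .
\end{equation}
The pairs with $\rho=\rho'$ contribute at most $16\cdot2^{j-n}$. If $\rho\neq\rho'$, we cancel the common suffix of $g'(\rho)$ and $g'(\rho')$ using the invariance of $\nu$. The inner product becomes $\langle\Phi_0\circ g_{i,0},\Phi_1\circ g_{i,1}\rangle$ or its conjugate, for some $i>j$. Here $\Phi_0$ and $\Phi_1$ are translates of $\Phi$ that do not depend on $g_{i,0}$ or $g_{i,1}$. By ergodicity, averaging over these two elements gives $|\int\Phi\,d\nu|^2+O(\kappa^N)$.

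To estimate this quantity, let $\mathcal H=\ker E_d$ and $\Xi=F'\otimes\overline{F'}\in\mathcal H\otimes\overline{\mathcal H}$. Then
\[
\Big|\int\Phi\,d\nu\Big|^2=\big\langle\Xi\circ g(\eta),\Xi\circ g(\zeta)\big\rangle .
\]
Averaging over $g_{j,0}$ and $g_{j,1}$ gives $\|A\|_2^2+O(\kappa^N)$, where $A$ is the projection of $\Xi$ onto the invariant vectors. View $A$ as a Hilbert--Schmidt operator on $\mathcal H$. It is a limit of averages of positive rank one operators of trace at most $1$, so it is positive with trace at most $1$. It also commutes with $\Gamma$. Its eigenspaces for nonzero eigenvalues are therefore subrepresentations of $\mathcal H$, and have dimension at least $d$. Hence all its eigenvalues are at most $1/d$, and $\|A\|_2^2\le1/d$.

We have shown that the expectation of \eqref{eq:term} is at most $16\cdot2^{j-n}+1/d+O(\kappa^N)$. The first term of $D(u_m)$ is at most $16$. Therefore the left side of \eqref{eq:33} is at most
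\[
16+\frac12\sum_{j=1}^n\Big(16\cdot2^{j-n}+\frac1d\Big)\le33 ,
\]
which proves the estimate.

The closed span of the finite-dimensional subrepresentations of $L_2(\nu)$ is the $L_2$-space of an invariant $\sigma$-algebra. Letting $d\to\infty$, we see that $F$ is measurable for this $\sigma$-algebra. The translates of $F$ generate the Borel sets of $\K$, so the spectrum is discrete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
We may assume $m\in\K$. The law of $\omega_Nm$ is $\mu^{*N}*\delta_m$. Since $\mu(e)>0$, we have $\|\mu^{*(N+1)}-\mu^{*N}\|_1\to0$. So every limit point $\nu$ of these laws is stationary. Part (i) now follows from Propositions \ref{prop:stiff} and \ref{prop:ap}.

For (ii), consider a unitary representation of $\SL_r(\Z)$ of dimension less than $d$. Each elementary matrix $e_{ij}$ is the commutator of two matrices $e_{il}$ and $e_{lj}$ that commute with it. These two matrices preserve every eigenspace of $e_{ij}$. Taking determinants on an eigenspace shows that the eigenvalue is a root of unity of order less than $d$. Hence $e_{ij}^{d!}$ acts trivially. For $r\ge3$, these powers normally generate the principal congruence subgroup of level $d!$ \cite{BMS}. So every $\gamma\equiv1\pmod{d!}$ acts trivially in the representation.

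It follows that $E_dF\circ\gamma=E_dF$ for every ergodic invariant measure. By Proposition \ref{prop:ap},
\[
\int|F\circ\gamma-F|^2\,d\nu\le40\,d^{-\sigma}
\]
for every ergodic invariant $\nu$, and then for every invariant $\nu$ by ergodic decomposition. Finally, $\E|m(\gamma\omega_N)-m(\omega_N)|^2$ is the integral of the continuous function $|F\circ\gamma-F|^2$ against the law of $\omega_Nm$. Part (ii) thus follows from (i).
\end{proof}

\section{Application to Hilbert transforms on lattices and buildings}

For a graph product, Lu and Xia \cite{LX2} consider the projection $L_s$ onto the elements whose type $w$ satisfies $\ell(sw)<\ell(w)$. They deduce from \cite{MR} that it is bounded on $L_p$ for all $1<p<\infty$. The type of an element is its Weyl distance from the identity in the associated right-angled building. So $L_s$ has an analogue for any group acting on a building with Weyl distance $\delta$. Given a chamber $c$ and a Coxeter generator $s$, it is the multiplier with symbol
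\[
m_s(\gamma)=
\begin{cases}
1&\text{if }\ell\big(s\,\delta(c,\gamma c)\big)<\ell\big(\delta(c,\gamma c)\big),\\
0&\text{otherwise.}
\end{cases}
\]
We refer to \cite{AB} for buildings. Let $X$ be the symmetric space or the Bruhat--Tits building of $G$, let $\overline X=X\cup\partial X$ be its visual compactification, and let $o\in X$.

\begin{thm}\label{thm:app}
Let $\Gamma$ be a higher rank lattice and $1<p<\infty$ with $p\neq2$.
\begin{enumerate}
\item[(i)] If $\Theta\in C(\overline X)$ and $\gamma\mapsto\Theta(\gamma o)$ lies in $M_p(\Gamma)$, then $\Theta$ is $G$-invariant on $\partial X$.
\item[(ii)] If $k$ is nonarchimedean, then $m_s\notin M_p(\Gamma)$ for every chamber $c$ of $X$ and every generator $s$.
\item[(iii)] If $G=\SL_r(\R)$ with $r\ge3$, then neither $\sgn(\gamma_{11}\gamma_{21})$ nor $\sgn\big(\sum_j\gamma_{1j}\gamma_{2j}\big)$ lies in $M_p(\Gamma)$.
\end{enumerate}
\end{thm}

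\begin{proof}
Let $b\in S$ satisfy $|\beta(b)|>1$ for every simple root $\beta$. The point $z_b=\lim_Nb^No\in\partial X$ has stabilizer $P$. Given $h\in G$, Lemma \ref{lem:mix} provides elements
\[
\omega_N=hu_Nb^Nu_N'\in\Gamma,\qquad u_N,u_N'\to e .
\]
They satisfy $\gamma\omega_No\to\gamma hz_b$ for all $\gamma\in\Gamma$.

(i) The symbol has the continuous boundary values $f(hP)=\Theta(hz_b)$. By Theorem \ref{thmB}, $\Theta$ is constant on the orbit $Gz_b$. The union of these orbits over all $b$ is dense in $\partial X$, and the conclusion follows by continuity.

(ii) Let $o$ be the barycentre of $c$, and let $o_s$ be the barycentre of its codimension one face of type $s$. We have $m_s(\gamma)=0$ exactly when $c$ is the projection of $\gamma c$ onto the $s$-panel of $c$. This holds exactly when the geodesic from $o_s$ to $\gamma o$ starts in the interior of $c$.

The ray from $o_s$ to $hz_b$ lies in an apartment, in which it is parallel to no wall. So it also starts in the interior of a chamber. Put $f(hP)=0$ if this chamber is $c$, and $f(hP)=1$ otherwise. Geodesics from $o_s$ depend continuously on their endpoint in $\overline X$. Hence $f$ is locally constant, and $m_s(\gamma\omega_N)\to f(\gamma hP)$ for all $\gamma$. In an apartment containing $c$, rays of this kind leave $o_s$ on both sides of the wall, so $f$ takes both values. Now apply Theorem \ref{thmB}.

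(iii) Take $b=\operatorname{diag}(b_1,\dots,b_r)$ with $b_1>\dots>b_r>0$, and put $\xi=he_1\in\R^r$. Then $b_1^{-N}\gamma\omega_N$ converges to the matrix whose first column is $\gamma\xi$ and whose other columns vanish. For almost every $h$, no vector $\gamma\xi$ has a zero coordinate. Both symbols therefore have the boundary values $f(hP)=\sgn(\xi_1\xi_2)$. This function is not constant, and Theorem \ref{thmB} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} P. Abramenko and K. S. Brown, \emph{Buildings: theory and applications}, Springer, 2008.

\bibitem{BCL} U. Bader, P.-E. Caprace and J. L\'ecureux, On the linearity of lattices in affine buildings and ergodicity of the singular Cartan flow, \emph{J. Amer. Math. Soc.} 32 (2019), 491--562.

\bibitem{BMS} H. Bass, J. Milnor and J.-P. Serre, Solution of the congruence subgroup problem for $SL_n$ ($n\ge3$) and $Sp_{2n}$ ($n\ge2$), \emph{Publ. Math. IH\'ES} 33 (1967), 59--137.

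\bibitem{BT} A. Borel and J. Tits, Groupes r\'eductifs, \emph{Publ. Math. IH\'ES} 27 (1965), 55--151.

\bibitem{Cotlar} M. Cotlar, A unified theory of Hilbert transforms and ergodic theorems, \emph{Rev. Mat. Cuyana} 1 (1955), 105--167.

\bibitem{Fur} H. Furstenberg, Random walks and discrete subgroups of Lie groups, in \emph{Advances in Probability and Related Topics}, vol. 1, Dekker, 1971, 1--63.

\bibitem{GPPW} A. Gonz\'alez-P\'erez, J. Parcet, J. P\'erez Garc\'ia and S. Wang, Radial Schur multipliers on trees and the failure of Fourier--Schur transference, arXiv:2610.15881.

\bibitem{GPX} A. Gonz\'alez-P\'erez, J. Parcet and R. Xia, Noncommutative Cotlar identities for groups acting on tree-like structures, arXiv:2209.05298.

\bibitem{HM} R. Howe and C. C. Moore, Asymptotic properties of unitary representations, \emph{J. Funct. Anal.} 32 (1979), 72--96.

\bibitem{KS} T. Kemp and R. Speicher, Strong Haagerup inequalities for free $\mathcal R$-diagonal elements, \emph{J. Funct. Anal.} 251 (2007), 141--173.

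\bibitem{KL} D. Kerr and H. Li, Independence in topological and $C^*$-dynamics, \emph{Math. Ann.} 338 (2007), 869--926.

\bibitem{LdlS} V. Lafforgue and M. de la Salle, Noncommutative $L^p$-spaces without the completely bounded approximation property, \emph{Duke Math. J.} 160 (2011), 71--116.

\bibitem{LL} X. Lai and S. Liu, Sharp exponents for completely bounded Schur approximation on $SL_3$ groups, arXiv:2612.13184.

\bibitem{LS} M. Larsen and A. Shalev, A probabilistic Tits alternative and probabilistic identities, \emph{Algebra Number Theory} 10 (2016), 1359--1371.

\bibitem{LX1} X.-Q. Lu and R. Xia, Hilbert transforms on Coxeter groups and groups acting on buildings, arXiv:2508.18176.

\bibitem{LX2} X.-Q. Lu and R. Xia, Hilbert transforms on graph products of finite von Neumann algebras, arXiv:2607.00194.

\bibitem{Mar} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

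\bibitem{MR} T. Mei and \'E. Ricard, Free Hilbert transforms, \emph{Duke Math. J.} 166 (2017), 2153--2182.

\bibitem{PRS} J. Parcet, \'E. Ricard and M. de la Salle, Fourier multipliers in $SL_n(\R)$, \emph{Duke Math. J.} 171 (2022), 1235--1297.

\bibitem{PR} J. Parcet and K. M. Rogers, Twisted Hilbert transforms vs Kakeya sets of directions, \emph{J. Reine Angew. Math.} 710 (2016), 137--172.

\bibitem{PST} J. Parcet, M. de la Salle and E. Tablate, The local geometry of idempotent Schur multipliers, \emph{Forum Math. Pi} 13 (2025).

\bibitem{PX} G. Pisier and Q. Xu, Non-commutative $L^p$-spaces, in \emph{Handbook of the Geometry of Banach Spaces}, vol. 2, North-Holland, 2003, 1459--1517.

\bibitem{Riesz} M. Riesz, Sur les fonctions conjugu\'ees, \emph{Math. Z.} 27 (1928), 218--244.

\bibitem{Rudin} W. Rudin, Some theorems on Fourier coefficients, \emph{Proc. Amer. Math. Soc.} 10 (1959), 855--859.

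\bibitem{dlS} M. de la Salle, Kakeya conjecture and high-rank lattice von Neumann algebras, arXiv:2602.14623.

\end{thebibliography}

\end{document}
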